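\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\a{\alpha}
\def\e{\epsilon}
\def\la{\lambda}
\def\s{\sigma}
\def\w{\mathcal W}
\def\E{\mathcal E}
\def\U{\mathcal U}
\def\A{\mathcal A}
\def\G{\mathcal G}
\def\Zy{\mathcal C}
\def\Po{\mathcal P}
\def\SR{\mathcal S}
\def\Id{\mathrm{Id}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Regularity of conjugacies on tori]{Sharp regularity of conjugacies for toral automorphisms and their perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

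\begin{abstract}
Let $H$ be a bi-Lipschitz conjugacy between an ergodic toral automorphism $L$ and a $C^{1+\text{H\"older}}$ diffeomorphism $f$. We prove that the H\"older regularity exponent of $H$ either equals that of $f$ or lies in an explicit finite set determined by $L$. Every value in this set occurs, and the set is empty exactly when $L$ is very weakly irreducible. We also obtain a bootstrap theorem for two nonlinear systems: a $C^1$ conjugacy between $C^\infty$ diffeomorphisms is $C^\infty$ if one of them is $C^1$-close to an irreducible hyperbolic automorphism. This proves the $C^\infty$ case of a conjecture of Gogolev.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Toral automorphisms and the bootstrap problem}
A matrix $L\in GL(d,\Z)$ acts as an automorphism of $\T^d=\R^d/\Z^d$. It is \emph{hyperbolic} if no eigenvalue has modulus one, \emph{ergodic} if no eigenvalue is a root of unity, and \emph{irreducible} if its characteristic polynomial is irreducible over $\Q$. By the theorem of Franks and Manning, every Anosov diffeomorphism $f$ of $\T^d$ satisfies
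\begin{equation}\label{conj}
L\circ H=H\circ f
\end{equation}
for a hyperbolic $L$ and a homeomorphism $H$. For ergodic $L$, such a conjugacy is unique up to an affine map \cite{W}. Usually $H$ is only H\"older. The \emph{bootstrap problem} asks whether a conjugacy that happens to be $C^1$ must be as smooth as the systems that it conjugates.

De la Llave \cite{L92} showed that for Anosov systems the answer is positive on $\T^2$, and also in any dimension if the conjugacy is $C^k$ for $k$ large in terms of the expansion and contraction rates. He also constructed counterexamples near reducible automorphisms. Gogolev \cite{G08} obtained $C^{1+\text{H\"older}}$ conjugacy from periodic data for pairs of $C^r$ diffeomorphisms near an irreducible $L$, and conjectured that this conjugacy is $C^{r-\e}$. Both diffeomorphisms in the conjecture may be nonlinear.

When one of the systems is linear and $r=\infty$, the bootstrap was proved by Gogolev on $\T^3$ \cite{G17}, and by Kalinin, Sadovskaya and Wang first for perturbations that are small in a high $C^k$ norm \cite{KSW23} and then globally \cite{KSW}. To state the last result, let $p$ range over the irreducible factors over $\Q$ of the characteristic polynomial of $L$, and let $\rho^+(p)$ and $\rho^-(p)$ be the largest and smallest moduli of the roots of $p$. The automorphism is \emph{very weakly irreducible} if these two numbers do not depend on $p$. For such $L$ and a $C^\infty$ diffeomorphism $f$, it is shown in \cite{KSW} that $H$ is $C^\infty$ if $L$ is hyperbolic and $H$ is a $C^1$ diffeomorphism, or if $L$ is ergodic and $H$ is a $C^{1+\text{H\"older}}$ diffeomorphism. The authors leave open whether $C^1$ is enough in the second case.

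\subsection{Regularity of conjugacy to an ergodic automorphism}
For a map $\phi$ we set $\reg\phi=\sup\{s:\phi\in C^s\}$, so that $\reg\phi=\infty$ means that $\phi$ is $C^\infty$. If $L$ is ergodic then $\rho^-(p)<1<\rho^+(p)$ for all $p$ by Kronecker's theorem, and we define the finite set
$$
\Sigma(L)=(1,\infty)\cap\Big\{\frac{\log|\la|}{\log\rho^+(p)},\ \frac{\log|\la|}{\log\rho^-(p)}\ :\ \la\text{ an eigenvalue of }L,\ \ p\text{ a factor}\Big\}.
$$
It is empty if and only if $L$ is very weakly irreducible. Our first theorem needs no irreducibility, hyperbolicity, or closeness assumption.

\begin{theorem}\label{linear}
Let $L$ be an ergodic automorphism of $\T^d$ and let $f$ be a $C^{1+\text{H\"older}}$ diffeomorphism conjugate to $L$ by a bi-Lipschitz homeomorphism $H$. Then $H$ is a $C^{1+\text{H\"older}}$ diffeomorphism, and
$$
\text{either}\quad \reg H=\reg f\quad\text{or}\quad \reg H\in\Sigma(L).
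$$
Conversely, for each $\s\in\Sigma(L)$ there are real-analytic diffeomorphisms arbitrarily $C^\infty$-close to $L$ and conjugate to it by a $C^1$ diffeomorphism $H$ with $\reg H=\s$.
\end{theorem}

\begin{corollary}\label{vwi}
Let $L$ be a very weakly irreducible ergodic automorphism and let $f$ be a $C^r$ diffeomorphism, $1<r\le\infty$. Any bi-Lipschitz conjugacy between $f$ and $L$ is a $C^s$ diffeomorphism for every $s<r$.
\end{corollary}

This contains both theorems of \cite{KSW}, answers the question left there, and gives the conjectured finite regularity when one system is linear. Theorem \ref{linear} also shows that very weak irreducibility is necessary, and that without it $\max\Sigma(L)$ is the exact threshold above which a conjugacy must be as regular as $f$. Ergodicity cannot be dropped, since $L\times\Id$ commutes with $C^k$ diffeomorphisms that are not $C^{k+1}$.

\subsection{Regularity of conjugacy between nonlinear systems}
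The methods of \cite{G17,KSW23,KSW} use the linearity of one of the two systems. For nonlinear pairs, bootstrap results are known under additional hypotheses. For example, Gogolev and Rodriguez Hertz \cite{GRH} recently treated $2$-pinched Anosov symplectomorphisms that are symplecto-rigid. Our second theorem holds on a full neighborhood of $L$.

\begin{theorem}\label{nonlinear}
Let $L$ be a hyperbolic automorphism of $\T^d$.
\begin{enumerate}
\item[(i)] If $L$ is irreducible, then it has a $C^1$-neighborhood $\U$ in $\mathrm{Diff}^\infty(\T^d)$ such that every $C^1$ diffeomorphism conjugating some $f\in\U$ to a $C^\infty$ diffeomorphism $g$ is $C^\infty$.
\item[(ii)] If $L$ is very weakly irreducible and $0<\nu<1$, the same holds for $C^{1+\nu}$ conjugacies, with $\U$ depending on $\nu$.
\end{enumerate}
\end{theorem}

If $L$ is not very weakly irreducible, then by Theorem \ref{linear} the conclusion of (ii) fails for small $\nu$ already with $f=L$. We do not settle whether (i) holds for all Anosov $f$ homotopic to $L$, or whether $C^1$ suffices in (ii). We also do not treat pairs of nonlinear diffeomorphisms of finite smoothness.

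\subsection{Applications to periodic data rigidity}
Two diffeomorphisms conjugate by $H$ have the \emph{same periodic data} if the derivatives of their return maps at $x$ and $H(x)$ are conjugate for each periodic point $x$. In the next two corollaries the cited results provide a $C^{1+\text{H\"older}}$ conjugacy. The first corollary solves a problem posed in \cite{G17}.

\begin{corollary}[of Theorem \ref{nonlinear} and \cite{GG}]
A hyperbolic automorphism of $\T^3$ with real spectrum has a $C^1$-neighborhood in which any two $C^\infty$ diffeomorphisms with the same periodic data are $C^\infty$ conjugate.
\end{corollary}

The case of complex eigenvalues on $\T^3$ is treated in \cite{MP}. In higher dimensions, Theorem \ref{nonlinear} shows that the conjugacy in \cite[Theorem A]{G08} is $C^\infty$ for $C^\infty$ diffeomorphisms near $L$, which is Gogolev's conjecture for $r=\infty$.

\begin{corollary}[of Corollary \ref{vwi} and \cite{Wa}]
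Let $f$ be a $C^r$ Anosov diffeomorphism of $\T^d$, $r\ge2$, whose linearization $L$ is irreducible. If $f$ and $L$ have the same periodic data, then the conjugacy is $C^s$ for every $s<r$.
\end{corollary}

\subsection{Proof strategy}
For Theorem \ref{linear} we first show that $DH$ is H\"older. Known results of this kind over partially hyperbolic systems use accessibility \cite{KS23}, which fails for $L$; we use quantitative equidistribution of stable leaves instead. Then we multiply $H^{-1}$ by the inverse of its derivative, in the sense of Bony's paraproduct \cite{B}. The result $u$ is exactly as regular as $H$, but $u\circ L-Lu$ is more regular. This is Alinhac's good unknown \cite{A}, which Alazard and Shao \cite{AS} use for conjugacy problems of KAM type. The linear equation for $u$ is analyzed along orbits of frequencies, in the spirit of Veech \cite{V}. As in \cite{KSW}, we use both the forward and the backward series, together with Katznelson's lemma.

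For Theorem \ref{nonlinear} we write the conjugacy on each unstable leaf in normal form coordinates and prove that it is a polynomial. If it is not, a suitable coefficient gives a family of non-polynomial functions $\psi_x$. Up to linear changes of variables, $\psi_x$ is constant along certain fast leaves and asymptotically constant along stable leaves. Paths made of such leaves reach a ball in a Diophantine subspace. This step is related to the linearity of jointly integrable foliations in \cite{GS}, and it uses Brouwer's theorem in the way Goto \cite{Go} does for path-connected subgroups. It follows that all $\psi_x$ are very close to linear transforms of a single function. A volume count then shows that this function has a locally transitive group of affine symmetries, which forces it to be a polynomial.

\section{Proof of Theorem \ref{linear}}\label{sec:linear}

In this section $L$ is ergodic, $L^*$ is its transpose, and $\R^d=E^s\oplus E^c\oplus E^u$ is the splitting into the stable, center and unstable subspaces of $L$.

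\subsection{Diophantine estimates}
For $\xi\in\R^d$ let $\xi_\mu\in\C^d$ be its component in the generalized eigenspace of $L^*$ with eigenvalue $\mu$. For $n\ge 0$ we have
\begin{equation}\label{growth}
|(L^*)^{\pm n}\xi|\ge c\,(n+1)^{-d}\,|\mu|^{\pm n}\,|\xi_\mu|.
\end{equation}
The following is a form of Katznelson's lemma \cite{Kz}.

\begin{lemma}\label{Katz}
There is $c>0$ such that for each $0\ne\xi\in\Z^d$ and each factor $p$, either $\xi_\mu=0$ for all roots $\mu$ of $p$, or $|\xi_\mu|\ge c|\xi|^{-d}$ for all of them.
\end{lemma}

\begin{proof}
The projection $\xi\mapsto\xi_\mu$ has entries in $\Q(\mu)$, and its Galois conjugates are the projections for the other roots of $p$. So after multiplication by a fixed integer, the coordinates of $\xi_\mu$ are algebraic integers whose conjugates are $O(|\xi|)$. A nonzero algebraic integer has norm of absolute value at least one.
\end{proof}

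We call an $L$-invariant subspace $F$ \emph{Diophantine} if for each $p$ its complexification contains the generalized eigenspace of some root of $p$. For instance, $E^s$ is Diophantine. Let $F_R$ be the cube $[0,R]^{\dim F}$ in a fixed orthonormal basis of $F$.

\begin{lemma}\label{equid}
Let $F$ be Diophantine. For any $\varphi\in C^{2d+1}(\T^d)$ and $x\in\T^d$, the average of $\varphi$ over $x+F_R$ differs from $\int\varphi$ by at most $CR^{-1}\|\varphi\|_{C^{2d+1}}$. The set $x+F_R$ is $CR^{-1/(3d+1)}$-dense in $\T^d$.
\end{lemma}

\begin{proof}
By Lemma \ref{Katz}, the restriction of $0\ne\xi\in\Z^d$ to $F$ has norm at least $c|\xi|^{-d}$. Hence the average of $e^{2\pi i\xi\cdot v}$ over $F_R$ is $O(R^{-1}|\xi|^d)$, and we sum the Fourier series. For the second claim take a bump function of width $\delta$. Its integral is of order $\delta^d$ and its $C^{2d+1}$ norm is of order $\delta^{-2d-1}$.
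\end{proof}

\subsection{Dyadic decomposition}
For $m\in C_c^\infty(\R^d)$ let $m_j$ be the Fourier multiplier on $\T^d$ with symbol $m(2^{-j}\xi)$. It is the convolution with $2^{jd}k(2^jt)$ for a Schwartz function $k$, so it is bounded on $L^\infty$ uniformly in $j$. We call $m$ \emph{annular} if it vanishes near $0$. Let $S_j$ be the multipliers given by an even function equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$, and put $\Delta_0=S_0$ and $\Delta_j=S_j-S_{j-1}$.

For $s>0$, the space $\Zy^s$ consists of the functions $w$ with $\|\Delta_jw\|_\infty=O(2^{-js})$. It equals $C^s$ when $s$ is not an integer. For $w\in\Zy^s$ and annular $m$, both $\|w-S_jw\|_\infty$ and $\|m_jw\|_\infty$ are $O(2^{-js})$. The paraproduct is $T_aw=\sum_{j\ge3}S_{j-3}a\,\Delta_jw$. We use the standard fact \cite[Chapter 2]{BCD} that
\begin{equation}\label{Bony}
aw-T_aw\in\Zy^s\quad\text{if }a\in\Zy^s,\ s>0,\text{ and }w\in L^\infty.
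\end{equation}

\begin{lemma}\label{comm}
If $a\in C^\a$ with $0<\a<1$, $w\in\Zy^s$, and $m$ is annular, then
$\|m_j(T_aw)-a\,m_jw\|_\infty=O(2^{-j(s+\a)})$.
\end{lemma}

\begin{proof}
There is $K$ such that for large $j$ we have $m_j(T_aw)=\sum m_j(S_{k-3}a\,\Delta_kw)$ and $m_jw=\sum m_j\Delta_kw$, with both sums over $|k-j|\le K$. It remains to note that $\|S_{k-3}a-a\|_\infty$ and the norm of the commutator $[m_j,a]$ on $L^\infty$ are $O(2^{-j\a})$.
\end{proof}

\subsection{The conjugacy is $C^{1+\text{H\"older}}$}
Let $G=H^{-1}$, $M=DG$ and $A=Df\circ G$. Then $A$ is $\a$-H\"older for some $0<\a<1$, the functions $M$ and $M^{-1}$ are essentially bounded, and \eqref{conj} gives
\begin{equation}\label{cocycle}
M(Lx)\,L=A(x)M(x)\quad\text{for almost every }x.
\end{equation}

\begin{proposition}\label{holder}
$M$ coincides almost everywhere with a H\"older function.
\end{proposition}

\begin{proof}
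For $t\in\R^d$ let $w_t(x)=M(x)^{-1}M(x+t)-I$. These functions are uniformly bounded, and $\|w_t\|_{L^1}\to0$ as $t\to0$. Writing $\Ad X=LXL^{-1}$, we obtain from \eqref{cocycle} that
$$
w_{Lt}\circ L=\Ad w_t+O(|t|^\a)\quad\text{in }L^\infty.
$$
We split $w_t=w^+_t+w^0_t+w^-_t$ according to the eigenvalues of $\Ad$ of modulus greater than, equal to, and less than one. Iterating forward for $w^+$ and backward for $w^-$ gives $\|w_t^\pm\|_\infty\le C(\theta^n+\Lambda^n|t|^\a)$ for all $n\ge0$, with some $\theta<1<\Lambda$. Hence $\|w^\pm_t\|_\infty\le C|t|^\beta$ for some $0<\beta\le\a$. On the middle component the powers of $\Ad$ grow polynomially, so for some $N$
\begin{equation}\label{middle}
w^0_t=\Ad^{-n}(w^0_{L^nt}\circ L^n)+O\Big(\sum_{k<n}(k+1)^N|L^kt|^\a\Big).
\end{equation}

\emph{Step 1.} Let $t\in E^s$. The sequence $\Ad^{-n}(w^0_{L^nt}\circ L^n)$ converges exponentially fast in $L^\infty$ to a function $w^*=w^0_t+O(|t|^\a)$. Since $w^0_{L^nt}\to0$ in $L^1$, we get $\Ad^nw^*\to0$ in $L^1$, and so almost everywhere along a subsequence. Now observe that
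\begin{equation}\label{noacc}
\begin{gathered}
\text{if all eigenvalues of a linear map have modulus at least one,}\\
\text{then no nonzero forward orbit accumulates at }0.
\end{gathered}
\end{equation}
This is seen by looking at the last nonzero coordinate in a triangularizing basis. Thus $w^*=0$. Arguing in the same way for $E^u$, we obtain
\begin{equation}\label{su}
\|M(\cdot+t)-M\|_\infty\le C|t|^\beta\quad\text{for }t\in E^s\oplus E^u.
\end{equation}

\emph{Step 2.} We claim that for some $N'$ and all $t\in\R^d$ and $v\in E^s$,
\begin{equation}\label{almostinv}
\|w_t(\cdot+v)-w_t\|_\infty\le C|t|^{\beta/2}\log^{N'}(2+|v|).
\end{equation}
By \eqref{su} and boundedness, we may assume that $t\in E^c$ and $0<|t|\le1/2$, and we need only consider $w^0_t$. Take $n\le C\log((2+|v|)/|t|)$ with $|L^nv|\le|t|$. By \eqref{su}, translation by $L^nv$ changes $w_{L^nt}$ by $O(|t|^\beta)$. Since $|L^kt|/|t|$ grows polynomially in $k$, \eqref{middle} bounds the change in $w_t^0$ by $Cn^{N'}|t|^\beta$. This proves the claim.

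\emph{Step 3.} Fix $j\ge3$ and put $B=\Delta_jM$, $u=M^{-1}B$, $R=2^{j(2d+2)}$ and $\eta=2^{-j\beta/3}$. The kernel $k_j$ of $\Delta_j$ is even and has zero integral, so $u=\int k_j(t)w_t\,dt$. By \eqref{almostinv},
\begin{equation}\label{uinv}
\|u(\cdot+v)-u\|_\infty\le C\eta\quad\text{for }v\in E^s_R.
\end{equation}
The functions $|B|^2$ and $(S_{j-3}M^{-1})B$ are uniformly bounded trigonometric polynomials of degree $O(2^j)$. By Bernstein's inequality and Lemma \ref{equid}, their averages over $x+E^s_R$ differ from their integrals by $O(2^{-j})$.

From \eqref{uinv} we get $|B(x)|\le C|B(x+v)|+C\eta$. Squaring and averaging over $v$ yields
$$
\|B\|_\infty\le C\|B\|_{L^2}+C\eta\le C\|u\|_{L^2}+C\eta.
$$
The function $(S_{j-3}M^{-1})B$ has zero integral, so averaging \eqref{uinv} over $v$ yields
$$
\|u\|_{L^2}\le C\eta+\|M^{-1}-S_{j-3}M^{-1}\|_{L^2}\,\|B\|_\infty.
$$
The coefficient of $\|B\|_\infty$ tends to zero as $j\to\infty$. Hence $\|\Delta_jM\|_\infty\le C\eta$ for large $j$, that is, $M\in\Zy^{\beta/3}$.
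\end{proof}

Thus $G$ and $H$ are $C^{1+\text{H\"older}}$ diffeomorphisms, and $1<\reg G=\reg H\le\reg f$.

\subsection{The linearized equation}

\begin{lemma}\label{lin}
Let $1<\s<s$ and suppose that $[\s,s]\cap\Sigma(L)=\emptyset$. If $u:\T^d\to\R^d$ is in $\Zy^\s$ and $u\circ L-Lu\in\Zy^s$, then $u\in\Zy^{s'}$ for all $s'<s$.
\end{lemma}

\begin{proof}
We put $L$ in triangular form over $\C$ and treat the coordinates of $u$ one at a time, decreasing $s$ slightly at each step. This reduces the lemma to a scalar equation $u\circ L-\la u=\phi\in\Zy^s$, where $\la$ is an eigenvalue of $L$. Since $\Sigma(L^{-1})=\Sigma(L)$, we may assume that $|\la|\ge1$. For every $N$,
\begin{align}
u&=\sum_{n=1}^{N}\la^{n-1}\phi\circ L^{-n}+\la^Nu\circ L^{-N},\label{back}\\
u&=-\sum_{n=0}^{N-1}\la^{-n-1}\phi\circ L^{n}+\la^{-N}u\circ L^{N}.\label{forw}
\end{align}
We will estimate all terms by the following observation. Let $w\in\Zy^t$ and $n\in\Z$, and suppose that $|(L^*)^n\xi|\ge K$ for each integer vector $\xi$ in the support of the symbol of $m_j$. Then
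\begin{equation}\label{basic}
\|m_j(w\circ L^{-n})\|_\infty\le CK^{-t},
\end{equation}
where $C$ depends only on $m$, $t$ and $w$. Indeed, $w=w'+w''$, where $w'$ has frequencies in $\{|\zeta|<K\}$ and $\|w''\|_\infty\le CK^{-t}$, and $m_j$ annihilates $w'\circ L^{-n}$.

Write $\xi=\xi^++\xi^-$, where $\xi^+$ is the sum of the components $\xi_\mu$ with $|\mu|^s\ge|\la|$. Using a partition of unity, write $\Delta_j=m^+_j+m^-_j$ for $j\ge1$, where $m^\pm$ is annular and $|\xi^\pm|\ge c$ on its support. We take $N=Kj$ with a large integer $K$.

Apply $m_j^+$ to \eqref{back}. On its support, $|(L^*)^n\xi|\ge c(n+1)^{-d}|\la|^{n/s}2^j$ by \eqref{growth}. So the $n$-th term of the sum is $O(n^{ds}2^{-js})$. For the last term, note that an integer $\xi$ in the support has $\xi_\mu\ne0$ for a root $\mu$ of some $p$ with $|\mu|^s\ge|\la|$. Then $\log|\la|/\log\rho^+(p)\le s$. This ratio is not in $[\s,s]$, so $\rho^+(p)^\s>|\la|$. Let $\rho$ be the smallest of the numbers $\rho^+(p)$ with this property. Lemma \ref{Katz} and \eqref{growth} give $|(L^*)^N\xi|\ge c(2^jN)^{-d}\rho^N$. By \eqref{basic}, the last term is at most $C(2^jN)^{d\s}(|\la|\rho^{-\s})^N$, which is $O(2^{-js})$ for large $K$.

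Apply $m_j^-$ to \eqref{forw}. On its support, $|(L^*)^{-n}\xi|\ge c|\la|^{-n/s}2^j$, so each term of the sum is $O(2^{-js})$. For integer $\xi$ in the support we also have $|(L^*)^{-N}\xi|\ge c(2^jN)^{-d}\rho^N$, now with $\rho=\min_p1/\rho^-(p)>1$. So the last term is again $O(2^{-js})$ for large $K$.

Altogether, $\|\Delta_ju\|_\infty\le Cj^{ds+1}2^{-js}$.
\end{proof}

\subsection{The bootstrap}
Suppose that $\s_0=\reg G$ is less than $\reg f$ and is not in $\Sigma(L)$. Take $0<\a<1$ so small that, with $\s=\s_0-\a/2$,
$$
1+\a<\s,\qquad \s+\a<\reg f,\qquad[\s,\s+\a]\cap\Sigma(L)=\emptyset.
$$
A lift of $G$ is the sum of a linear map and a periodic function $q\in\Zy^\s$. We have $M\in\Zy^{\s-1}$ and $A=Df\circ G\in\Zy^{\s-1+\a}$, and both $A$ and $M^{-1}$ are $\a$-H\"older. By \eqref{Bony} and Lemma \ref{comm}, for every annular $m$,
\begin{equation}\label{AM}
m_j(AM)=A\,m_jM+O(2^{-j(\s-1+\a)}).
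\end{equation}
Up to constants, $Dq$ equals $M$ and, by \eqref{cocycle}, $D(q\circ L)$ equals $AM$. Also $m_j=2^{-j}\sum_km^k_j\partial_k$ with the annular symbols $m^k(\xi)=m(\xi)\xi_k/(2\pi i|\xi|^2)$. Let $\doteq$ denote equality up to $O(2^{-j(\s+\a)})$ in $L^\infty$. Then \eqref{AM} gives
$$
m_j(q\circ L)\doteq A\,m_jq.
$$
Now let $u=T_{M^{-1}}q$. By Lemma \ref{comm}, $m_ju\doteq M^{-1}m_jq$ for every annular $m$, and in particular $u\in\Zy^\s$. For any $w$ we have $m_j(w\circ L)=(m'_jw)\circ L$, where $m'=m\circ L^*$ is also annular. Therefore
$$
m_j(u\circ L)\doteq(M^{-1}\circ L)\,m_j(q\circ L)\doteq(M^{-1}\circ L)A\,m_jq=LM^{-1}m_jq\doteq L\,m_ju.
$$
Thus $u\circ L-Lu\in\Zy^{\s+\a}$. By Lemma \ref{lin}, $u\in\Zy^{s}$ for all $s<\s+\a$. Since $\Delta_jq\doteq M\Delta_ju$, the same is true of $q$. This contradicts $\s+\a>\s_0$ and proves the first part of the theorem.

\subsection{Examples}
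We adapt the construction of de la Llave \cite{L92}; see also \cite{G08}. Let $\s\in\Sigma(L)$. Passing to inverses if necessary, we may assume that $\s=\log|\la|/\log\rho^+(p)$. Since $|\la|>\rho^+(p)$, we have $p(\la)\ne0$. Take an eigenvector $v\in\C^d$ of $L$ for $\la$ and $0\ne\xi\in\Z^d$ with $p(L^*)\xi=0$. The vectors $\xi_n=(L^*)^n\xi$ satisfy $\xi_n\cdot v=0$, and $|\xi_n|$ is comparable to $\rho^+(p)^n$ for $n\ge0$. Set
$$
f(x)=Lx+\delta\,\mathrm{Re}\big(e^{2\pi i\xi\cdot x}v\big),\qquad
q(x)=\delta\,\mathrm{Re}\sum_{n\ge0}\la^{-n-1}e^{2\pi i\xi_n\cdot x}v.
$$
The function $q$ is invariant under translations by the span of $\mathrm{Re}\,v$ and $\mathrm{Im}\,v$, and takes values in this span. So $H=\Id+q$ has inverse $\Id-q$, and $q\circ f=q\circ L$. Since $Lq-q\circ L=f-L$, equation \eqref{conj} holds. The series converges in $C^s$ for $s<\s$, and its coefficients decay too slowly for $q$ to be in $C^s$ with $s>\s$. This completes the proof of Theorem \ref{linear}.

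\section{Proof of Theorem \ref{nonlinear}}

\subsection{The setting}
From now on $L$ is hyperbolic. The letters $b$, $c$ and $\a$ denote positive constants that \emph{depend only on $L$}, with $b$ large and $c$ and $\a$ small. The letter $C$ denotes constants that may also depend on the diffeomorphisms. All of them may change from line to line. The neighborhood $\U$ is determined by a small $\e>0$, on which we will impose finitely many conditions of the form $b\e<c$, and in case (ii) also $4\e<\nu\chi_1$.

Here $0<\chi_1<\dots<\chi_\ell$ are the logarithms of the moduli of the unstable eigenvalues of $L$. Let $E^u=E^1\oplus\dots\oplus E^\ell$ be the corresponding splitting, and define $E^{\ge j}$ and $E^{>j}$ as the obvious partial sums. We choose a $C^1$-open neighborhood $\U$ in which every $f$ has the following standard properties \cite{KH,P}.
\begin{itemize}
\item $f$ is Anosov, with foliations $\w^s$ and $\w^u$, and $h\circ f=L\circ h$ for a homeomorphism $h$ close to the identity. Both $h$ and $h^{-1}$ are $\a$-H\"older. We denote the fixed point $h^{-1}(0)$ by $o$.
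\item The unstable bundle has an invariant $\a$-H\"older splitting $\E^1\oplus\dots\oplus\E^\ell$ close to that of $L$. Let $\iota_x:E^u\to\E^u_x$ be the isomorphism that inverts the projection $\E^i_x\to E^i$ for each $i$. Then $Df^n|_{\E^i}$ and its inverse have norms at most $Ce^{(\chi_i+\e)n}$ and $Ce^{(-\chi_i+\e)n}$ for $n\ge0$.
\item In $\R^d$, the leaves of $\w^u$ and of the foliation $\w^\ell$ tangent to $\E^\ell$ are uniformly $C^\infty$ graphs of slope at most one over $E^u$ and $E^\ell$ respectively.
\end{itemize}
We use the same letters for maps of $\T^d$ and their lifts to $\R^d$.

Let $f\in\U$ and $H\circ f=g\circ H$ be as in the theorem. If $H_0$ is a $C^\infty$ diffeomorphism that is $C^1$-close to $H$, then $H_0^{-1}\circ g\circ H_0$ is $C^1$-close to $f$. So we may assume that $g\in\U$. By the growth rates, $DH$ maps each $\E^i$ for $f$ to the one for $g$.

\subsection{Normal forms}
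Write $a\in E^u$ as $(a_1,\dots,a_\ell)$. A polynomial has \emph{type} $\beta=(\beta_1,\dots,\beta_\ell)$ if it is homogeneous of degree $\beta_k$ in each $a_k$. The \emph{weight} of this type is $\sum\beta_k\chi_k$. Let $\Po_w$ be the span of the polynomials of weight at most $w$. Let $\bar\SR$ be the Lie group of polynomial diffeomorphisms of $E^u$ whose $E^i$ component has coordinates in $\Po_{\chi_i}$ for each $i$, and let $\SR\subset\bar\SR$ be the stabilizer of $0$. Each $P\in\bar\SR$ has the form
\begin{equation}\label{triang}
P_i(a)=A_i(P)\,a_i+(\text{a polynomial in }a_1,\dots,a_{i-1}),\qquad A_i(P)\in GL(E^i).
\end{equation}
We order types lexicographically, with $\beta_\ell$ the most significant entry. If $q$ has type $\beta$, then
\begin{equation}\label{lex}
q\circ P=q\circ\mathrm{diag}(A_1(P),\dots,A_\ell(P))+(\text{terms of lower type}).
\end{equation}
We apply the theory of non-stationary normal forms, which goes back to Guysinsky and Katok \cite{GK}, to the contraction $f^{-1}$ of $\w^u$.

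\begin{theorem}[{\cite[Theorem 4.6]{K}}]
If $\e$ is small in terms of $L$, then there are $C^\infty$ diffeomorphisms $\Phi_x:E^u\to\w^u(x)$ with $\Phi_x(0)=x$ and $D\Phi_x(0)=\iota_x$, which depend continuously on $x$ in the $C^\infty$ topology on compact sets, such that
$$
P_x=\Phi_{fx}^{-1}\circ f\circ\Phi_x\in\SR\qquad\text{and}\qquad\Phi_y^{-1}\circ\Phi_x\in\bar\SR\quad\text{for }y\in\w^u(x).
$$
\end{theorem}

In particular, $\Phi_x$ maps the subspaces parallel to $E^\ell$ to leaves of $\w^\ell$. Let $P^n_x=\Phi_{f^nx}^{-1}\circ f^n\circ\Phi_x$ for $n\in\Z$. By \eqref{lex}, composition with $P_x$ is block triangular on each $\Po_w$, with diagonal blocks given by the maps $A_k(P_x)$, which represent $Df|_{\E^k}$. Products of bounded block triangular matrices grow like their diagonal blocks, up to a polynomial factor. Hence for $n\ge0$ and any fixed $w>\chi_i$,
\begin{equation}\label{rates}
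\begin{aligned}
\|q\circ P^n_x\|&\le Ce^{(\chi_i+b\e)n}\|q\|&&\text{for }q\in\Po_{\chi_i},\\
\dist(q\circ P^{-n}_x,\Po_{\chi_i})&\le Ce^{-(\chi_i+c)n}\|q\|&&\text{for }q\in\Po_w.
\end{aligned}
\end{equation}
The second line uses the gap between $\chi_i$ and the next weight. Since $P_x^{-n}$ has degree at most $b$ and contracts the unit ball at the same rate as $f^{-n}$ contracts $\w^u$, we also have
\begin{equation}\label{contr}
|P_x^{-n}(a)|\le Ce^{-\chi_1n/2}(1+|a|)^b.
\end{equation}

\subsection{The conjugacy in normal form coordinates}
Let $\Phi'_x$ be the normal form chart for $g$ at $H(x)$, let $Q_x\in\SR$ be the corresponding normal form of $g$, and put
$$
H_x=(\Phi'_x)^{-1}\circ H\circ\Phi_x:E^u\to E^u.
$$
These maps fix $0$ and depend continuously on $x$ in the $C^1$ topology on compact sets. Their derivatives preserve $E^\ell$. They satisfy
\begin{equation}\label{equiv}
H_{fx}=Q_x\circ H_x\circ P_x^{-1}\qquad\text{and}\qquad H_y=T'\circ H_x\circ T^{-1}\quad\text{for }y\in\w^u(x),
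\end{equation}
where $T=\Phi_y^{-1}\circ\Phi_x$ and $T'=(\Phi'_y)^{-1}\circ\Phi'_x$ are in $\bar\SR$.

Given $a$, choose $n\le b\log(2+|a|)+C$ such that $|P^{-n}_x(a)|\le1$. Iterating the first identity $n$ times and using \eqref{rates} and \eqref{contr}, we see that $H_x$ and $DH_x$ are bounded by $C(1+|a|)^b$. So there is an integer $\kappa$, depending only on $L$, such that
\begin{equation}\label{kappa}
|\Psi(a)|+\|D\Psi(a)\|\le C(1+|a|)^\kappa\quad\text{for }\Psi=Q\circ H_x\circ P,
\end{equation}
uniformly in $x$ and in $P,Q$ from a compact subset of $\bar\SR$.

We will prove that the maps $H_x$ are polynomial. The inductive step is the following theorem, where $H_{x,i}$ denotes the $E^i$ component of $H_x$.

\begin{theorem}\label{ind}
Let $1\le i,j\le\ell$. Suppose that for all $x$ the map $H_x$ is polynomial on $E^{>j}$ and the components $H_{x,1},\dots,H_{x,i-1}$ are polynomial on $E^{\ge j}$. Then $H_{x,i}$ is polynomial on $E^{\ge j}$ for all $x$.
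\end{theorem}

We apply it for $j=\ell,\dots,1$ and, for each $j$, for $i=1,\dots,\ell$. It follows that $H_x$ is a polynomial on $E^u$, of degree at most $\kappa$ by \eqref{kappa}. Hence $H$ is uniformly $C^\infty$ along $\w^u$. The same argument for $f^{-1}$ and $g^{-1}$ shows that $H$ is uniformly $C^\infty$ along $\w^s$. By Journ\'e's lemma \cite{J}, a map that is uniformly $C^\infty$ along two transverse continuous foliations with uniformly smooth leaves is $C^\infty$. So Theorem \ref{nonlinear} follows from Theorem \ref{ind}.

\section{Proof of Theorem \ref{ind}}

\subsection{Outline of the proof}
We rely on three propositions, which are proved in Section \ref{props}. The first is the only place where an irreducibility assumption is used. Let
$$
Z_x=\{v\in E^\ell:\ \partial_vH_x\text{ is constant on }E^u\}\qquad\text{and}\qquad\mathcal Z(x)=\Phi_x(Z_x).
$$

\begin{proposition}\label{fast}
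The subspace $Z_x$ depends continuously on $x$, and the sets $\mathcal Z(x)$ form an $f$-invariant partition. The subspace $F\subset E^u$ spanned by the vectors $h(y)-h(x)$, with $x\in\R^d$ and $y\in\mathcal Z(x)$, is Diophantine.
\end{proposition}

A \emph{$K$-path} is a sequence of at most $K$ steps. Each step goes from a point $x$ either to a point of $\w^s(x)$ within leafwise distance $K$, or to $\Phi_x(v)$ with $v\in Z_x$ and $|v|\le K$.

\begin{proposition}\label{access}
There are $K$ and an open ball $B$ in $F$ such that every point of $h^{-1}(B)$ is the endpoint of a $K$-path starting at $o$.
\end{proposition}

The third proposition says that normal forms are H\"older in the base point, up to the action of $\SR$. It applies to $g$ as well.

\begin{proposition}\label{compare}
Fix $R\ge1$. If $\delta=|x-y|$ is small enough, then there is $P\in\SR$ such that $DP(0)=I+O(\delta^\a)$ and $|\Phi_y(P(a))-\Phi_x(a)|\le C\delta^\a$ for $|a|\le R$. Moreover, $P\to\Id$ uniformly in $x$ and $y$ as $\delta\to0$.
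\end{proposition}

Assuming that Theorem \ref{ind} fails, we define non-polynomial functions $\psi_x$, show that they are H\"older in $x$, compare them all with $\psi_o$, and finally show that $\psi_o$ is a polynomial.

\subsection{The leading non-polynomial coefficient}
By the hypothesis and \eqref{equiv}, $H_x$ is polynomial on every affine subspace parallel to $E^{>j}$. The same is then true of each map $\Psi$ in \eqref{kappa}, and the degree is at most $\kappa$. So we can write
$$
\Psi_i(a_j+a')=\sum_\beta\Psi_{i,\beta}(a_j)(a'),\qquad a_j\in E^j,\quad a'\in E^{>j}.
$$
Here $\beta=(\beta_{j+1},\dots,\beta_\ell)$, and $\Psi_{i,\beta}$ takes values in the space $V_\beta$ of $E^i$-valued polynomials of type $\beta$ on $E^{>j}$. (If $j=\ell$, there is a single term and $V_\beta=E^i$.) By interpolation, $\Psi_{i,\beta}(a_j)$ is a fixed linear combination of the values $\Psi_i(a_j+a')$ at finitely many fixed points $a'$ with $|a'|\le1$. In particular, it satisfies the bound \eqref{kappa}.

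Suppose that the theorem fails. Let $\beta$ be the largest type such that $(H_x)_{i,\beta}$ is not a polynomial for some $x$. Put
$$
V=V_\beta,\qquad[\Psi]=\Psi_{i,\beta},\qquad\psi_x=[H_x]:E^j\to V.
$$
We write $\equiv$ for equality modulo polynomials of degree at most $\kappa$. The group $\G=GL(E^j)\times GL(V)$ acts on functions by
\begin{equation}\label{action}
(\gamma\psi)(a)=\gamma_2\,\psi(\gamma_1^{-1}a).
\end{equation}
Let $|\gamma|$ be the largest of the norms of $\gamma_1^{\pm1}$ and $\gamma_2^{\pm1}$. For $P\in\SR$ and $Q\in\bar\SR$, define $\gamma(P,Q)\in\G$ by
$$
\gamma_1=A_j(P),\qquad\gamma_2(q)=A_i(Q)\circ q\circ\mathrm{diag}(A_{j+1}(P),\dots,A_\ell(P))^{-1}.
$$
If $t_\tau$ is the translation by $\tau\in E^j$, then
\begin{equation}\label{rule}
[Q\circ H_x\circ t_\tau\circ P^{-1}]\equiv\gamma(P,Q)\big(\psi_x\circ t_\tau\big).
\end{equation}
Indeed, by \eqref{triang} and the hypothesis, the $i$-th component of $Q\circ H_x$ equals $A_i(Q)H_{x,i}$ plus a polynomial on $E^{\ge j}$. The map $P^{-1}$ preserves $E^{\ge j}$, and on it acts on $a_j$ by $A_j(P)^{-1}$. By \eqref{lex}, the coefficient of type $\beta$ receives the stated contribution from type $\beta$, and all other contributions come from larger types, whose coefficients are polynomial. So the two sides differ by a polynomial, and its degree is at most $\kappa$ by \eqref{kappa}.

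From \eqref{equiv} and \eqref{rule} we obtain three relations.
\begin{enumerate}
\item[(a)] $\psi_{fx}\equiv\A_x\psi_x$, where $\A_x=\gamma(P_x,Q_x)$.
\item[(b)] If $y=\Phi_x(\tau)$ with $\tau\in E^j$ and $|\tau|\le1$, then $\psi_y\equiv\gamma(\psi_x\circ t_\tau)$ with $|\gamma|\le C$.
\item[(c)] If $y=\Phi_x(v)$ with $v\in Z_x$ and $|v|\le K$, then $\psi_y\equiv\gamma\psi_x$ with $|\gamma|\le C(K)$.
\end{enumerate}
For (b) take $P=T\circ t_\tau$ and $Q=T'$. For (c) note that $H_x(a+v)=H_x(a)+H_x(v)$, so $H_y=Q\circ H_x\circ P^{-1}$ with $P=T\circ t_v$ and $Q=T'\circ t_{H_x(v)}$.

The cocycle $\A$ is $\a$-H\"older, as it is built from $Df$ and $Dg$ restricted to the bundles $\E^k$. Let $z\in\G$ be the central element with the scalar components $e^{\chi_j}$ and $e^{\chi_i-\sum\beta_k\chi_k}$. The iterates of $\A$ satisfy
\begin{equation}\label{pinch}
\A^n_x=z^n\tilde\A^n_x,\qquad\text{where }|\tilde\A^n_x|\le Ce^{b\e n}\text{ for }n\ge0.
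\end{equation}

\subsection{H\"older continuity of $\psi_x$}
For $R\ge1$ let $\|\psi\|_R$ be the distance, in the supremum norm on the ball of radius $R$, from $\psi$ to the polynomials of degree at most $\kappa$. By \eqref{kappa},
\begin{equation}\label{lip}
\|\psi_x\|_R\le CR^\kappa\quad\text{and}\quad\|u\psi_x-\psi_x\|_R\le CR^{\kappa+1}\|u-I\|\quad\text{for }u\in\G\text{ near }I.
\end{equation}
Let $\delta=|x-y|$ be small. Apply Proposition \ref{compare} with a large radius to $f$ at $x,y$ and to $g$ at $H(x),H(y)$, and call the resulting maps $P$ and $Q$. For $|a|\le3$ we have, up to errors $O(\delta^\a)$,
$$
\Phi'_y(H_y(Pa))=H(\Phi_y(Pa))\approx H(\Phi_xa)=\Phi'_x(H_xa)\approx\Phi'_y(Q(H_xa)).
$$
The charts are uniformly bi-Lipschitz on bounded sets, so $H_y=Q\circ H_x\circ P^{-1}+O(\delta^\a)$ on the ball of radius $2$. Since $\gamma(P,Q)=I+O(\delta^\a)$, it follows from \eqref{rule} and \eqref{lip} that $\|\psi_y-\psi_x\|_1\le C\delta^\a$. For $\delta$ bounded below this estimate is trivial.

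For $R\ge1$ choose $n\le b\log R+C$ such that, for all $x$, the first component of $(\A^n_x)^{-1}$ maps the ball of radius $R$ into the unit ball. With $x'=f^{-n}x$, $y'=f^{-n}y$ and $u=\A^n_{x'}(\A^n_{y'})^{-1}$, relation (a) gives
$$
\psi_x-\psi_y\equiv\A^n_{x'}(\psi_{x'}-\psi_{y'})+(u\psi_y-\psi_y).
$$
Here $|x'-y'|\le e^{bn}\delta$ and $\|u-I\|\le Ce^{bn}\delta^\a$. Hence $\|\psi_x-\psi_y\|_R\le CR^b\delta^\a$. (If $u$ is not near $I$, this follows from the first bound in \eqref{lip}.) So we can fix $\kappa'\ge\kappa$, depending only on $L$, for which the seminorm
$$
\|\psi\|=\sup_{R\ge1}R^{-\kappa'}\|\psi\|_R
$$
satisfies
\begin{equation}\label{norm}
\|\psi_x\|\le C,\qquad\|\psi_x-\psi_y\|\le C\dist(x,y)^\a,\qquad\|\gamma\psi\|\le|\gamma|^b\,\|\psi\|.
\end{equation}
Translations by bounded vectors are uniformly bounded operators for this seminorm, and $\|\psi\|=0$ exactly when $\psi\equiv0$.

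\subsection{Comparison with the fixed point}

\begin{lemma}\label{allpoints}
For every $y\in\T^d$ and $n\ge0$ there is $\gamma\in\G$ such that
$$
|\gamma|\le Ce^{b\e n}\qquad\text{and}\qquad\|\psi_y-\gamma\psi_o\|\le Ce^{-cn}.
$$
\end{lemma}

\begin{proof}
We first show that if $x$ and $x'$ are joined by a $K$-path, then for each $n\ge0$ there is $\gamma$ with
\begin{equation}\label{asym}
|\gamma|\le C(K)\qquad\text{and}\qquad\|z^n(\psi_{x'}-\gamma\psi_x)\|\le C(K)e^{-cn},
\end{equation}
where $c$ does not depend on $K$. Since $z$ is central, \eqref{norm} shows that this property passes to concatenations of paths, with the same $c$ and a larger $C(K)$. So it is enough to consider one step. For a step along $\mathcal Z$ it follows from (c).

For a stable step let $\gamma^{(n)}=(\A^n_{x'})^{-1}\A^n_x$. The points $f^nx$ and $f^nx'$ are at distance at most $Ce^{-cn}$. By \eqref{pinch} and the H\"older continuity of $\A$, we have $\|\gamma^{(n+1)}-\gamma^{(n)}\|\le Ce^{(b\e-c)n}$, and likewise for the inverses. So $|\gamma^{(n)}|$ is bounded. By (a),
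$$
z^n(\psi_{x'}-\gamma^{(n)}\psi_x)\equiv(\tilde\A^n_{x'})^{-1}(\psi_{f^nx'}-\psi_{f^nx}),
$$
and \eqref{asym} follows from \eqref{pinch} and \eqref{norm}.

By Proposition \ref{access}, \eqref{asym} holds for $x=o$ and all $x'\in h^{-1}(B)$, with one value of $K$. Applying $\tilde\A^n_{x'}$ and using $z^n\psi_o\equiv(\tilde\A^n_o)^{-1}\psi_o$, we get
$$
\big\|\psi_{f^nx'}-\tilde\A^n_{x'}\,\gamma\,(\tilde\A^n_o)^{-1}\psi_o\big\|\le Ce^{(b\e-c)n}.
$$
The set $L^nB$ contains a cube of $F$ with side $C^{-1}e^{\chi_1n/2}$. By Proposition \ref{fast}, Lemma \ref{equid} and the H\"older continuity of $h^{-1}$, we can choose $x'$ with $\dist(f^nx',y)\le Ce^{-cn}$. The lemma now follows from \eqref{norm}.
\end{proof}

\subsection{Symmetries of $\psi_o$}
Let $\psi=\psi_o$. We extend the action \eqref{action} to the group $\tilde\G=\mathrm{Aff}(E^j)\times GL(V)$, and denote by $U_\tau\in\tilde\G$ the element that acts by composition with $t_\tau$. Let
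$$
S=\{s\in\tilde\G:\ s\psi\equiv\psi\}.
$$
A smooth compactly supported test function $\omega$ that annihilates the polynomials of degree at most $\kappa$ defines a functional bounded in $\|\cdot\|$, and $u\mapsto\langle u\psi,\omega\rangle$ is smooth on $\tilde\G$. Hence $S$ is a closed subgroup, and its Lie algebra consists of those $X$ for which the distribution $X\psi$ is $\equiv0$.

Let $\mathfrak m$ be a complement to this Lie algebra. There are finitely many $\omega_k$ as above such that $X\mapsto(\langle X\psi,\omega_k\rangle)_k$ is injective on $\mathfrak m$. Therefore $|X|\le C\|\exp(X)\psi-\psi\|$ for small $X\in\mathfrak m$. Every $u$ near the identity can be written as $\exp(X)s$, with small $X\in\mathfrak m$ and $s$ in a compact symmetric neighborhood $S_0$ of the identity in $S$. Put $Y=\{s_1(0):s\in S_0\}\subset E^j$. We conclude that
\begin{equation}\label{loj}
\dist(u_1^{-1}(0),Y)\le C\|u\psi-\psi\|\quad\text{for all }u\text{ in a fixed neighborhood of the identity.}
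\end{equation}

\begin{lemma}\label{open}
The orbit map $S\to E^j$, $s\mapsto s_1(0)$, is a submersion.
\end{lemma}

\begin{proof}
This map has constant rank. If the rank is less than $\dim E^j$, then the $\eta$-neighborhood of $Y$ has volume at most $C\eta$ for small $\eta$.

Fix a large $n$. By (b) and Lemma \ref{allpoints}, for each $\tau$ in the unit ball of $E^j$ there is $\gamma_\tau\in\G$ with
$$
|\gamma_\tau|\le\Lambda:=Ce^{b\e n}\qquad\text{and}\qquad\|U_\tau\psi-\gamma_\tau\psi\|\le Ce^{-cn}.
$$
Let $\eta_0$ be small and independent of $n$. Divide the unit ball into at most $C\Lambda^b$ sets, on each of which both $\tau$ and $\gamma_\tau$ vary by at most $\eta_0/\Lambda$. If $\tau$ and $\tau'$ are in the same set, then $u=\gamma_\tau^{-1}U_{\tau-\tau'}\gamma_{\tau'}$ lies in the neighborhood from \eqref{loj}. Moreover,
$$
u\psi-\psi=\gamma_\tau^{-1}U_{\tau-\tau'}(\gamma_{\tau'}\psi-U_{\tau'}\psi)+\gamma_\tau^{-1}(U_\tau\psi-\gamma_\tau\psi),
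$$
so $\|u\psi-\psi\|\le C\Lambda^be^{-cn}$. Also $u_1^{-1}(0)=(\gamma_{\tau'})_1^{-1}(\tau-\tau')$. Fixing $\tau'$ and using \eqref{loj}, we see that each of the sets has outer measure at most $C\Lambda^be^{-cn}$. So the unit ball has volume at most $Ce^{(b\e-c)n}$ for all large $n$, which is absurd.
\end{proof}

By the lemma, for $a$ near $0$ we can choose $s=s(a)\in S$ smoothly with $s_1(0)=a$. The polynomial $q_s=s\psi-\psi$ depends smoothly on $s$, since its coefficients are given by pairings with test functions. Evaluating it at $a$ gives $\psi(a)=s_2\psi(0)-q_s(a)$. So $\psi$ is $C^\infty$ near $0$.

By (a) we have $\psi\equiv\A^n_o\psi$ for all $n$. Hence $\psi$ is smooth everywhere, and for $k>\kappa$, any $a$, and large $n$, we get $\|D^k\psi(a)\|\le C_ke^{(b-k\chi_1/2)n}$. For large $k$ this tends to zero. Thus $\psi$ is a polynomial, and $\psi\equiv0$ by \eqref{kappa}. Lemma \ref{allpoints} then gives $\psi_y\equiv0$ for all $y$, contrary to the choice of $\beta$. This proves Theorem \ref{ind}, given the three propositions.

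\section{Proofs of Propositions \ref{fast}, \ref{access} and \ref{compare}}\label{props}

\subsection{Proof of Proposition \ref{fast}}
By \eqref{triang}, every $P\in\bar\SR$ satisfies $P(a+v)=P(a)+A_\ell(P)v$ for $v\in E^\ell$. Also $\partial_vH_x$ takes values in $E^\ell$ for such $v$. So \eqref{equiv} gives
$$
Z_{fx}=A_\ell(P_x)Z_x\qquad\text{and}\qquad Z_y=A_\ell(\Phi_y^{-1}\circ\Phi_x)Z_x\quad\text{for }y\in\w^u(x).
$$
Hence the sets $\mathcal Z(x)$ form an invariant partition, and $F$ is $L$-invariant. The set $\{(x,v):v\in Z_x\}$ is closed, so $\dim Z_x$ is upper semicontinuous. It is constant along the leaves of $\w^u$, which are all dense, so it is constant. It follows that $Z_x$ is continuous.

\emph{Case} (i). Let $v$ be a complex eigenvector of $A_\ell(P_o)$ whose eigenvalue $\mu$ has the largest modulus, and let $w(a)=DH_o(a)v$. The map $A_\ell(Q_o)$ is conjugate to $A_\ell(P_o)$ by $DH_o(0)$. So all eigenvalues of $J=\mu A_\ell(Q_o)^{-1}$ have modulus at least one. Differentiating $H_o\circ P_o=Q_o\circ H_o$ gives $w\circ P_o^{-1}=Jw$. Therefore
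$$
J^n(w(a)-w(0))=w(P_o^{-n}a)-w(0)\to0.
$$
By \eqref{noacc}, $w$ is constant. So the real and imaginary parts of $v$ lie in $Z_o$, and $F\ne0$. Since $L$ is irreducible, its eigenvalues are simple, and every nonzero invariant subspace is Diophantine.

\emph{Case} (ii). Iterating \eqref{equiv} backward and using \eqref{contr} and the H\"older continuity of $DH$, we get for each fixed $a$
$$
\|(DH_x(a)-DH_x(0))|_{E^\ell}\|\le Ce^{(2\e-\nu\chi_1/2)n}\to0.
$$
So $Z_x=E^\ell$ and $\mathcal Z=\w^\ell$. The leaves of $\w^\ell$ are Lipschitz graphs. Thus for distinct points $y,y'$ of one leaf, $|f^ny-f^ny'|$ grows at least at the rate $e^{(\chi_\ell-\e)n}$. As $h-\Id$ is bounded, so does $|L^n(h(y)-h(y'))|$, and hence $h(y)-h(y')$ has a nonzero $E^\ell$ component. The $E^\ell$ component of $h$ is therefore injective on the leaf, and its image is open by invariance of domain. So $F$ projects onto $E^\ell$. Being invariant, it contains $E^\ell$, and it is Diophantine by very weak irreducibility. \qed

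\subsection{Proof of Proposition \ref{access}}
We work in $\R^d$ in the coordinates given by $h$. There $o$ is the origin and stable leaves are parallel to $E^s$. Let $\Pi_x:E^\ell\to Z_x$ be the orthogonal projection, and define
$$
\Gamma(h(x),v)=h(\Phi_x(\Pi_xv))-h(x)\in F,\qquad v\in E^\ell.
$$
The function $\Gamma$ is continuous and $\Z^d$-periodic in its first argument. It vanishes for $v=0$, and its values span $F$. A \emph{move} of size $|s|+|v|$ is a map
$$
a\mapsto a+\Gamma(a+s,v),\qquad a\in F,\quad s\in E^s,\quad v\in E^\ell.
$$
It is realized by a stable step, a step along $\mathcal Z$, and a stable step back. Let $m=\dim F$ and $I=[0,N]^m$, where $N$ is an integer. Call a continuous map $a:I\to F$ \emph{admissible} if for some $K$ each of its values is obtained from $0$ by at most $K$ moves of size at most $K$. It suffices to find an admissible map whose image contains a ball.

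\smallskip
\emph{Claim.} If $a$ is admissible, $y\in\R^d$, $v\in E^\ell$, and $\theta:I\to[0,1]$ is continuous, then $a+\Gamma(y,\theta v)$ is a uniform limit of admissible maps.

\smallskip
The points $y_\tau=y+\Gamma(y,\tau v)$, $0\le\tau\le1$, lie in one element of the partition $h(\mathcal Z)$. So there is a continuous function $v(\tau,\tau')\in E^\ell$ with $v(\tau,\tau)=0$ and $y_{\tau'}=y_\tau+\Gamma(y_\tau,v(\tau,\tau'))$.

Fix $\eta>0$. Since $E^s$ is dense in $\T^d$, there are an open cover $O_1,\dots,O_k$ of $I$ of multiplicity at most $m+1$ and vectors $s_1,\dots,s_k\in E^s$ such that $a(t)+s_l$ is $\eta$-close to $y$ in $\T^d$ for $t\in O_l$. Take a subordinate partition of unity $\{\varphi_l\}$ and put $\tau_l=\theta\,(\varphi_1+\dots+\varphi_l)$, with $\tau_0=0$. Define admissible maps by
$$
a_0=a,\qquad a_l=a_{l-1}+\Gamma\big(a_{l-1}+s_l,\,v(\tau_{l-1},\tau_l)\big),
$$
and let $e_l=a_l-a-\Gamma(y,\tau_lv)$. Outside $O_l$ we have $e_l=e_{l-1}$. On $O_l$ the point $a_{l-1}+s_l$ is within $\eta+|e_{l-1}|$ of $y_{\tau_{l-1}}$ in $\T^d$. Hence
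$$
|e_l|\le|e_{l-1}|+\omega(\eta+|e_{l-1}|),
$$
where $\omega$ is a modulus of continuity of $\Gamma$ on a compact set independent of $\eta$. At each $t$ the error changes at most $m+1$ times. So $e_k\to0$ uniformly as $\eta\to0$, which proves the claim.

Now choose a basis $w_r=\Gamma(y_r,v_r)$, $1\le r\le m$, of $F$, and let $\theta(\tau)=\min\{1,\max\{0,\tau\}\}$. By repeated use of the claim, the map
$$
t\mapsto\sum_{r=1}^m\sum_{n=0}^{N-1}\Gamma\big(y_r,\theta(t_r-n)v_r\big)
$$
is a uniform limit of admissible maps. It differs from the linear isomorphism $W(t)=\sum t_rw_r$ by at most a constant independent of $N$. So there is an admissible $a$ with $|W^{-1}a(t)-t|\le C_0$, where $C_0$ does not depend on $N$. Take $N>2C_0$. If $t_0\in I$ is at distance more than $C_0$ from the boundary, then $t\mapsto t_0+t-W^{-1}a(t)$ maps $I$ to itself. By Brouwer's theorem it has a fixed point $t$, and then $a(t)=W(t_0)$. Thus $a(I)$ contains a ball. \qed

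\subsection{Proof of Proposition \ref{compare}}
Let $n$ be the integer part of $b_0^{-1}\log(1/\delta)$, where $b_0$ is a large constant depending only on $L$. Put $x'=f^{-n}x$ and $y'=f^{-n}y$, so that $|x'-y'|\le e^{bn}\delta\le1$. Let $\sigma:\w^u(x')\to\w^u(y')$ be the map that acts on the $E^u$ coordinate of these graphs by translation and sends $x'$ to $y'$.

For $\zeta\in\w^u(x')$, the point $h^{-1}(h(\zeta)+h(y')-h(x'))$ lies in $\w^u(y')$ and is within $C|x'-y'|^\a$ of $\zeta$. As the leaves are Lipschitz graphs, $|\sigma(\zeta)-\zeta|\le C|x'-y'|^\a$. The map $\theta=\Phi_{y'}^{-1}\circ\sigma\circ\Phi_{x'}$ fixes $0$, and its derivatives of each order are uniformly bounded on the unit ball. Define
$$
\Theta=P^n_{y'}\circ\theta\circ P_x^{-n},\qquad\text{so that}\qquad\Phi_y\circ\Theta=f^n\circ\sigma\circ f^{-n}\circ\Phi_x.
$$
If $b_0$ is large enough, then
\begin{equation}\label{Theta}
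|\Phi_y\circ\Theta-\Phi_x|\le Ce^{bn}(e^{bn}\delta)^\a\le Ce^{-n}.
\end{equation}
By continuity of the charts, $\Theta\to\Id$ uniformly on the ball of radius $R$ as $\delta\to0$.

Let $q$ be a coordinate function on $E^i$, and let $\varphi=q\circ P^n_{y'}\circ\theta$. By \eqref{rates}, the derivatives of $\varphi$ of each fixed order on the unit ball are $O(e^{(\chi_i+b\e)n})$. Let $\varphi_N$ be its Taylor polynomial at $0$ of degree $N$. By \eqref{contr}, we can choose $N$ depending only on $L$ so that $(\varphi-\varphi_N)\circ P_x^{-n}=O(e^{-n})$ on the ball of radius $R$. By \eqref{rates} again, $\varphi_N\circ P_x^{-n}$ is within $Ce^{(b\e-c)n}$ of $\Po_{\chi_i}$.

Since $q\circ\Theta=\varphi\circ P_x^{-n}$, we obtain a polynomial map $P$ with $P(0)=0$, whose $E^i$ component has coordinates in $\Po_{\chi_i}$ for each $i$, such that $|P-\Theta|\le Ce^{-cn}$ on this ball. Then $P\to\Id$ as $\delta\to0$, so $P\in\SR$ for small $\delta$. By \eqref{Theta}, $|\Phi_y\circ P-\Phi_x|\le C\delta^\a$ on the ball. Both $\Phi_y\circ P$ and $\Phi_x$ are bounded in $C^2$ there, so interpolation gives $\iota_yDP(0)-\iota_x=O(\delta^{\a/2})$. Since $\iota$ is H\"older, $DP(0)=I+O(\delta^\a)$ after decreasing $\a$. \qed

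\smallskip
This completes the proof of Theorem \ref{nonlinear}.

\end{document}
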